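\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\mc}{\mathcal}
\newcommand{\scrL}{\mathscr{L}}
\newcommand{\scrK}{\mathscr{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}

\title{Negatively curved metrics with a linear length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

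\begin{abstract}
We prove that a closed negatively curved manifold is locally symmetric as soon as its marked length spectrum is that of an isometric action of its fundamental group on a symmetric space of noncompact type. The symmetric space may have any dimension and any rank, and nothing is assumed on the action. The same holds for logarithms of spectral radii of linear representations, for Hilbert lengths, and for every linear length functional of an Anosov representation. We also show that the refraction flow of a Zariski dense Anosov subgroup of a simple Lie group is conjugate to a smooth contact Anosov flow only for lattices in rank one, and that the known contact Axiom A realizations of refraction flows have the least possible dimension. All these results follow from a rank inequality for areas of Lagrangian quadrilaterals near a hyperbolic periodic orbit.
\end{abstract}

\maketitle

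\section{Introduction}

\subsection{Motivation}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature, and let $\Gamma:=\pi_1(M)$. The \emph{marked length spectrum} $\ell_g:\Gamma\to\R_+$ assigns to each element its translation length on the universal cover $\widetilde M$. A representation $\rho:\Gamma\to G$ into a reductive group provides other length functions on $\Gamma$, built from the moduli of its eigenvalues. Both kinds are periods of H\"older flows in the most studied cases, and they obey the same counting laws. One may ask when two such functions coincide. There are three cases.

\subsubsection{Two metrics}
This is the problem of Burns and Katok \cite{BK85}. It was solved for surfaces by Otal and Croke \cite{Ota90,Cro90} and for nearby metrics by Guillarmou and Lefeuvre \cite{GL19}. Hamenst\"adt \cite{Ham99}, using \cite{BCG95}, solved it when one of the two metrics is locally symmetric.

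\subsubsection{Two representations}
Here the answer is algebraic. Benoist \cite{Ben97} showed that the Jordan projections of a Zariski dense subgroup of a semisimple group satisfy no linear relation. Applied to the product of two representations, this gives rigidity; see also \cite{DK00}.

\subsubsection{A metric and a representation}
Much less is known in the mixed case. Hamenst\"adt's theorem treats the situation where $\rho(\Gamma)$ is a cocompact lattice in rank one. Fricker and Furman \cite{FF22} proved that a negatively curved surface can share its marked length spectrum with a quasi-Fuchsian group of $\mathbb H^3$ only if it is hyperbolic. To our knowledge the question has remained open in general, already for convex cocompact actions of $\Gamma$ on $\mathbb H^N$ with $3\leq\dim M<N$. The difficulty is that the limit set of $\rho$ is a fractal and that the Anosov splitting of $g$ is only H\"older continuous. Neither side can be differentiated.

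\subsubsection{Content of the present paper}
We settle the mixed case in every dimension and rank, without any pinching assumption.

Our starting point is the approach of Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW26}, which builds on work of Delarue, Monclair and Sanders \cite{DMS25a,DMS25b}. They regard all length functions of an Anosov representation as the periods of one smooth vector-valued cocycle, defined on a manifold much larger than the fractal trapped set, and they do analysis on that manifold. They use this to construct a resonance spectrum. We use the same idea for rigidity, and we enlarge both sides of the problem.
\begin{itemize}
\item For the representation, the larger manifold is the flag manifold. On it the cross ratio of $\rho$ is analytic.
\item For the metric, it is the space of $N$-jets of horospheres. On it the cross ratio of $g$ is smooth, up to an error which decays along a periodic orbit as fast as we wish when $N$ is large.
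\end{itemize}
Equality of lengths then becomes an identity between two smooth functions on a thin subset of the product. We extend this identity to the Zariski closure of the subset, where it can be differentiated. The result is a bound on the size of the flag manifold, which only lattices satisfy.

\subsection{Rigidity of linear length spectra}

Let $G$ be the group of real points of a reductive algebraic group. We denote by $\fa$ a Cartan subspace, by $W$ the Weyl group, and by $\lambda:G\to\fa_+$ the Jordan projection onto a closed Weyl chamber.

\begin{theorem}[Convex length functions]\label{theorem:convex}
Let $\Phi:\fa\to\R$ be convex, positively homogeneous of degree one and $W$-invariant. Let $\rho:\Gamma\to G$ be any homomorphism. If
\[
\ell_g(\gamma)=\Phi\big(\lambda(\rho(\gamma))\big),\qquad\forall\gamma\in\Gamma,
\]
then $(M,g)$ is locally symmetric.
\end{theorem}

Taking for $\Phi$ a Euclidean norm, or the largest coordinate when $G=\mathrm{GL}_N(\R)$, we obtain:

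\begin{corollary}\label{corollary:equivalence}
The following statements are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $(M,g)$ is locally symmetric;
\item $\Gamma$ acts isometrically on some symmetric space of noncompact type, with translation lengths $\ell_g$;
\item there are $c>0$ and a finite-dimensional real representation $\rho$ of $\Gamma$ such that $\rho(\gamma)$ has spectral radius $e^{c\,\ell_g(\gamma)}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{corollary}

For Anosov representations, convexity can be dropped. Given a set $\theta$ of simple roots, let $P_\theta$ be the associated parabolic subgroup and $\fa_\theta^*$ the span of the fundamental weights indexed by $\theta$.

\begin{theorem}[Anosov representations]\label{theorem:anosov}
Let $G$ be semisimple, let $\rho:\Gamma\to G$ be $P_\theta$-Anosov and let $\varphi\in\fa_\theta^*$. If $\ell_g=\varphi\circ\lambda\circ\rho$, then $(M,g)$ is locally symmetric.
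\end{theorem}

In both theorems the proof gives more when $G$ is simple and $\rho$ is Zariski dense: $G$ has rank one and $\rho(\Gamma)$ is a cocompact lattice. For instance, the holonomy of a non-hyperbolic strictly convex projective structure on $M$ is Zariski dense \cite{Ben00}. Its Hilbert lengths are therefore never those of a negatively curved metric.

\subsection{Contact models of refraction flows}

Let $G$ be connected and semisimple, and let $\Gamma<G$ be a torsion-free, Zariski dense, $P_\theta$-Anosov subgroup. Each $\varphi\in\fa_\theta^*$ which is positive on the limit cone defines a flow on a compact space $\scrK_\varphi$ with periods $\varphi(\lambda(\gamma))$. This is Sambarino's \emph{refraction flow} \cite{Sam24}. A \emph{contact model} for it is a $C^\infty$ Reeb flow on a manifold $\mc N$, together with a time-preserving topological conjugacy from $\scrK_\varphi$ onto a hyperbolic set of that flow. We set
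\begin{equation}\label{equation:r}
r(\varphi):=\sum_{\alpha>0,\ \langle\varphi,\alpha\rangle\neq0}\dim\fg_\alpha .
\end{equation}

\begin{theorem}[Dimension of contact models]\label{theorem:models}
\begin{enumerate}[label=\emph{(\roman*)}]
\item Every contact model satisfies $\dim\mc N\geq2r(\varphi)+1$.
\item If $G$ is simple and the refraction flow is conjugate to a $C^\infty$ contact Anosov flow on a closed manifold, then $G$ has rank one and $\Gamma$ is a cocompact lattice.
\end{enumerate}
\end{theorem}

If $\langle\varphi,\alpha\rangle>0$ for all $\alpha\in\theta$, then $r(\varphi)=\dim G/P_\theta$. In that case the flows of \cite{DMS25b,GLW26} are contact models of dimension $2r(\varphi)+1$, so item (i) is sharp.

\subsection{Perspectives}

\subsubsection{Other flows}
The contact assumption cannot be removed from Theorem \ref{theorem:models}\,(i). The quasi-Fuchsian flows of Ghys \cite{Ghy92} are smooth three-dimensional Anosov flows whose periods are the average of two hyperbolic length spectra, and for them $r(\varphi)=2$. We do not know which other refraction flows have a smooth Anosov model.

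\subsubsection{Other length functions}
The inequality $r(\varphi)\leq\dim M-1$ of Proposition \ref{proposition:rank-metric} holds for all linear forms and all Zariski dense representations. We deduce rigidity from it only when $\varphi$ is dominant or $\rho$ is Anosov.

\subsection{Comparison with earlier work}

\subsubsection{Rigidity}
The theorems of Hamenst\"adt, Otal and Croke are used in our last step, and we do not reprove them. Our contribution is to show that no other representation can occur. Theorem \ref{theorem:convex} extends the result of \cite{FF22} from surfaces to all dimensions, and from $\mathrm{PSL}_2(\mathbb C)$ to all reductive groups.

\subsubsection{Regularity}
Benoist \cite{Ben04} proved that the boundary of a divisible strictly convex set is $C^2$ only for ellipsoids. That statement concerns the given differentiable structure, whereas Theorem \ref{theorem:models}\,(ii) excludes every smooth contact model. The rigidity results of \cite{BFL92} and the matching functions of \cite{GRH24} require a differentiable Anosov splitting, which is not available here.

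\subsubsection{Tools}
The interpretation of the cross ratio as a symplectic area is due to Otal \cite{Ota92}; see also \cite{Ham99}. Labourie \cite{Lab07} characterized Hitchin representations by a rank condition on their cross ratios. Jets of one invariant foliation along the leaves of the other appear in the templates of Tsujii and Zhang \cite{TZ23}. We use the geometric idea of \cite{GLW26}, but not its microlocal results.

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{section:rank}, we prove the rank inequality for symplectic maps;
\item In \S\ref{section:structure}, we collect the facts on reductive groups that we need;
\item In \S\ref{section:metrics}, we prove Theorems \ref{theorem:convex} and \ref{theorem:anosov};
\item In \S\ref{section:models}, we prove Theorem \ref{theorem:models}.
\end{itemize}

\subsection{Notation and conventions}
Smooth means $C^\infty$. A \emph{contraction} is a diffeomorphism germ at a fixed point whose eigenvalues lie in the open unit disc. Estimates $\mc O(\cdot)$ refer to the limit $n\to\infty$, and their constants may depend on all other data. For $\gamma\neq e$ in a torsion-free hyperbolic group, $\gamma^\pm$ are its attracting and repelling boundary points.

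\section{A rank inequality at hyperbolic fixed points}\label{section:rank}

\subsection{Lagrangian quadrilaterals}

Let $T$ be a smooth symplectic diffeomorphism defined near a hyperbolic fixed point, in dimension $2m$. Its local stable and unstable manifolds are transverse Lagrangians. We choose Darboux coordinates $(q,p)\in\R^m\times\R^m$ in which they are $\{p=0\}$ and $\{q=0\}$ respectively, and we fix a small ball $\mathbb B\subset\R^m$ around $0$.

Let $S,R\in C^\infty(\mathbb B)$ vanish at $0$ and be small in $C^2$. The Lagrangians
\[
\Lambda_S:=\{q=\nabla S(p)\},\qquad\Lambda'_R:=\{p=\nabla R(q)\}
\]
meet at a single point $(q_*,p_*)$, which is the unique critical point of $S(p)+R(q)-q\cdot p$. We denote the critical value by
\begin{equation}\label{equation:area}
\mc A(S,R):=S(p_*)+R(q_*)-q_*\cdot p_*.
\end{equation}
Consider the quadrilateral whose sides lie successively in $\{p=0\}$, $\Lambda_S$, $\Lambda_R'$ and $\{q=0\}$. The integrals of $q\cdot dp$ along these sides are $0$, $S(p_*)$, $R(q_*)-q_*\cdot p_*$ and $0$. Hence $\mc A(S,R)$ is its symplectic area.

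\begin{definition}
An \emph{unstable sequence} is a sequence $(S_n)_{n\geq n_0}$ of smooth functions vanishing at $0$, which tends to $0$ in $C^\infty(\mathbb B)$, and such that $T$ maps the germ of $\Lambda_{S_n}$ at $p=0$ to the germ of $\Lambda_{S_{n+1}}$ at $p=0$. A \emph{stable sequence} $(R_n)$ is defined in the same way, with $T^{-1}$ and the germs of $\Lambda'_{R_n}$ at $q=0$.
\end{definition}

\subsection{Statement}

\begin{theorem}[Rank inequality]\label{theorem:rank}
Let $A,B$ be linear contractions of $\R^d$, let $\beta$ be a smooth function near $(0,0)\in\R^d\times\R^d$, and let $E,E'\subset\R^d$ be Zariski dense. Suppose that we are given an unstable sequence $(S_n^x)$ for each $x\in E$, and a stable sequence $(R_n^y)$ for each $y\in E'$. Suppose that for each $(x,y)\in E\times E'$,
\begin{equation}\label{equation:hypothesis}
\mc A(S_n^x,R_n^y)=\beta(A^nx,B^ny)\qquad\text{for all large }n.
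\end{equation}
Then $\rank\partial_x\partial_y\beta(0,0)\leq m$.
\end{theorem}

No continuity in $x$ or $y$ is required of the sequences. In our applications $E$ and $E'$ are countable.

\subsection{Passing to the Zariski closure}

A \emph{polynomial contraction} is a polynomial automorphism $f$ of $\R^D$ such that the degrees of the iterates $f^n$ are bounded and the coefficients of $f^n$ tend to $0$ exponentially fast. Linear contractions are polynomial contractions, and so are Cartesian products of polynomial contractions. We use the normal form theorem of Sternberg \cite{Ste57} (see also \cite{GK98}): \emph{every smooth contraction is smoothly conjugate, near its fixed point, to a polynomial contraction}.

\begin{lemma}\label{lemma:zariski}
Let $f$ be a polynomial contraction of $\R^D$, let $F$ be smooth near $0$, and let $\eps>0$. Let $E\subset\R^D$ be a set such that $F(f^nw)=\mc O(\eps^n)$ for each $w\in E$. Let $\sigma$ be a smooth map from an open subset $U$ of a Euclidean space into $\R^D$, with values in the Zariski closure of $E$. Then $F\circ f^n\circ\sigma=\mc O(\eps^n)$ in $C^2(K)$ for every compact $K\subset U$.
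\end{lemma}

\begin{proof}
Let $\kappa_1<1$ be such that the coefficients of $f^n$ are $\mc O(\kappa_1^n)$. Let $P$ be the Taylor polynomial of $F$ at $0$ of an order $k$ with $\kappa_1^{k-1}\leq\eps$. Then $(F-P)\circ f^n=\mc O(\eps^n)$ in $C^2$ on compact sets. It thus suffices to treat $P$, and we know that $P(f^nw)=\mc O(\eps^n)$ for each $w\in E$.

The polynomials $P\circ f^n$ all lie in a finite-dimensional space $\mc V$. Let $\mc I\subset\mc V$ be the subspace of those vanishing on $E$. Evaluation at finitely many suitable points of $E$ defines a norm on $\mc V/\mc I$, so $P\circ f^n=\mc O(\eps^n)$ in $\mc V/\mc I$. Elements of $\mc I$ vanish on the Zariski closure of $E$. Composition with $\sigma$ is therefore a well-defined linear map $\mc V/\mc I\to C^2(K)$, and the claim follows.
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{theorem:rank}]
The points $(\nabla S_n^x(0),0)$ form an orbit of $T$ on the stable manifold. The points $(0,\nabla R_n^y(0))$ form an orbit of $T^{-1}$ on the unstable manifold. Hence there is $\kappa<1$, depending only on $T$, such that
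\begin{equation}\label{equation:basepoints}
|\nabla S_n^x(0)|+|\nabla R_n^y(0)|=\mc O(\kappa^n).
\end{equation}
Set $\kappa_0:=\|A^{-1}\|^{-1}\|B^{-1}\|^{-1}$. We fix $N\geq2$ so large that $\eps:=\kappa^{N+1}<\kappa_0$. Let $J$ be the space of polynomials on $\R^m$ of degree at most $N$ without constant term, and let $jS\in J$ be the Taylor polynomial of $S$ at $0$.

\medskip
\emph{Step 1: truncation.} We claim that
\begin{equation}\label{equation:truncation}
\mc A(S_n^x,R_n^y)=\mc A(jS_n^x,jR_n^y)+\mc O(\eps^n).
\end{equation}
Write $S=S_n^x$, $R=R_n^y$, and consider $S_t:=S+t(jS-S)$ and $R_t:=R+t(jR-R)$ for $t\in[0,1]$. For large $n$ these functions are small in $C^2$, and their gradients at $0$ do not depend on $t$. By \eqref{equation:basepoints}, the critical point $(q_t,p_t)$ is $\mc O(\kappa^n)$. Since $\mc A$ is a critical value,
\[
\partial_t\mc A(S_t,R_t)=(jS-S)(p_t)+(jR-R)(q_t).
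\]
The right-hand side is $\mc O(\kappa^{(N+1)n})$, because $S_n^x$ and $R_n^y$ are bounded in $C^{N+1}$. This proves \eqref{equation:truncation}.

\medskip
\emph{Step 2: the function $\mc A$ on jets.} The function $\mc A$ is smooth near the origin of $J\times J$. Its derivative in the first variable is $\partial_S\mc A(\dot S)=\dot S(p_*)$. This depends on $R$ only through $p_*\in\R^m$. Consequently
\begin{equation}\label{equation:rank-area}
\rank\partial_S\partial_R\mc A\leq m
\end{equation}
at every point near the origin.

\medskip
\emph{Step 3: the dynamics on jets.} The map $T$ preserves $\{p=0\}$. If $S$ is small, the image of the germ of $\Lambda_S$ at $p=0$ is thus the germ at $p=0$ of some $\Lambda_{\widetilde S}$, with $\widetilde S(0)=0$. The jet $j\widetilde S$ depends only on $jS$, and it does so smoothly. We obtain a diffeomorphism germ $\mc T$ of $(J,0)$ such that $jS^x_{n+1}=\mc T(jS^x_n)$ for large $n$.

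An infinitesimal Lagrangian deformation of $\{q=0\}$ is a closed $1$-form on $\{q=0\}$, and this identification is natural under symplectic maps. Hence
\[
d\mc T_0(\dot S)=j(\dot S\circ T_u^{-1}),\qquad T_u:=T|_{\{q=0\}}.
\]
The eigenvalues of this map are nonempty products of eigenvalues of the contraction $T_u^{-1}$, so $\mc T$ is a contraction.

By Sternberg's theorem, $\mc T\circ\psi=\psi\circ f$ for a local diffeomorphism $\psi:(\R^D,0)\to(J,0)$ and a polynomial contraction $f$. For $x\in E$, the point $w(x):=f^{-n}\psi^{-1}(jS_n^x)$ is independent of $n$ large, and $jS_n^x=\psi(f^nw(x))$. The same construction for $T^{-1}$ gives $\psi'$, $f'$ and $w'(y)$ with $jR_n^y=\psi'(f'^nw'(y))$.

\medskip
\emph{Step 4: differentiation.} Consider the function
\[
F(w,x,w',y):=\mc A(\psi(w),\psi'(w'))-\beta(x,y),
\]
which is smooth near the origin, and the sets
\[
\widehat E:=\{(w(x),x)~:~x\in E\},\qquad\widehat E':=\{(w'(y),y)~:~y\in E'\}.
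\]
By \eqref{equation:hypothesis} and \eqref{equation:truncation}, $F$ is $\mc O(\eps^n)$ along the orbit of each point of $\widehat E\times\widehat E'$ under the polynomial contraction $f\times A\times f'\times B$.

Let $Z$ be the real Zariski closure of $\widehat E$. Its projection to $\R^d$ is semialgebraic and Zariski dense, so it has nonempty interior. A semialgebraic surjection has a semialgebraic section, and a semialgebraic map is smooth on a dense open set \cite{BCR98}. There is thus a smooth map $x\mapsto(\sigma(x),x)\in Z$ on some nonempty open set $U\subset\R^d$. Likewise there is a smooth map $y\mapsto(\sigma'(y),y)$ from a nonempty open set $U'$ to the Zariski closure $Z'$ of $\widehat E'$. The Zariski closure of $\widehat E\times\widehat E'$ is $Z\times Z'$. Lemma \ref{lemma:zariski} then gives
\begin{equation}\label{equation:c2}
\mc A\big(\psi(f^n\sigma(x)),\psi'(f'^n\sigma'(y))\big)-\beta(A^nx,B^ny)=\mc O(\eps^n)
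\end{equation}
in $C^2$, locally on $U\times U'$.

Fix $(x,y)\in U\times U'$ and apply $\partial_x\partial_y$ to \eqref{equation:c2}. By \eqref{equation:rank-area}, the first term gives a matrix of rank at most $m$. The second term gives
\[
(A^n)^\top\,(\partial_x\partial_y\beta)(A^nx,B^ny)\,B^n .
\]
If $\rank\partial_x\partial_y\beta(0,0)>m$, the $(m+1)$-th singular value of this matrix is at least $c\kappa_0^n$ for large $n$, with $c>0$. Its distance to the matrices of rank at most $m$ is then at least $c\kappa_0^n$. This contradicts $\eps<\kappa_0$.
\end{proof}

\section{Structure theory}\label{section:structure}

In this section, $G$ is the group of real points of a Zariski connected reductive group with at least one restricted root. The group $\Gamma$ is torsion-free, hyperbolic and non-elementary, and $\rho:\Gamma\to G$ has Zariski dense image.

\subsection{Notation}

Let $P^\pm=LN^\pm$ be opposite minimal parabolic subgroups, with $P:=P^+$. Their common Levi factor $L$ is the product of a compact group and of $\exp\fa$. Let $\fn^\pm$ be the Lie algebras of $N^\pm$. The \emph{big cell} $\mc B:=N^-LN^+$ is Zariski open in $G$. We define the analytic map $\nu:\mc B\to\fa$ by letting $e^{\nu(h)}$ be the component of $h$ in $\exp\fa$. It satisfies
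\begin{equation}\label{equation:nu}
\nu(p^-hp^+)=\nu(p^-)+\nu(h)+\nu(p^+),\qquad p^\pm\in P^\pm,\ h\in\mc B.
\end{equation}

For each simple root $\alpha$ there is an irreducible representation $\tau_\alpha$ with a one-dimensional highest weight space $\R v_\alpha$, whose highest weight $\chi_\alpha$ is orthogonal to the other simple roots and not to $\alpha$ \cite{Tit71}. If $v_\alpha^*$ is the linear form dual to $v_\alpha$ in the weight decomposition, then
\begin{equation}\label{equation:tits}
\chi_\alpha(\nu(h))=\log|v_\alpha^*(\tau_\alpha(h)v_\alpha)|.
\end{equation}
Moreover $\chi_\alpha(\lambda(h))$ is the logarithm of the spectral radius of $\tau_\alpha(h)$. The $\chi_\alpha$ and the characters of $G$ span $\fa^*$.

We fix an invariant nondegenerate symmetric form $\langle\cdot,\cdot\rangle$ on $\fg$, positive on $\fa$. For $\varphi\in\fa^*$, let $h_\varphi\in\fa$ be the dual vector. We say that $\varphi$ is \emph{dominant} if $h_\varphi\in\fa_+$. Let $Q_\varphi\supset P$ be the parabolic subgroup whose Levi factor is the centralizer of the dominant Weyl conjugate of $h_\varphi$. With $r(\varphi)$ as in \eqref{equation:r}, we have $\dim G/Q_\varphi=r(\varphi)$.

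\subsection{Loxodromic elements}

We call $\gamma\in\Gamma$ \emph{loxodromic} if $\lambda(\rho(\gamma))$ lies in the interior of $\fa_+$. Such elements exist. The closed cone $\scrL$ generated by $\lambda(\rho(\Gamma))$ is convex, and it is already generated by the loxodromic elements \cite{Ben97,AMS95}.

If $\gamma$ is loxodromic, the powers of $\tau_\alpha(\rho(\gamma))$, divided by the corresponding powers of the top eigenvalue, converge to a projector of rank one. Together with \eqref{equation:tits}, this gives two standard estimates \cite{Ben97}. First, if $\rho(\gamma)\in L$ and $\nu(\rho(\gamma))$ lies in the interior of $\fa_+$, then
\begin{equation}\label{equation:one}
\lambda(\rho(\gamma)^nh)-n\lambda(\rho(\gamma))\longrightarrow\nu(h),\qquad\forall h\in\mc B.
\end{equation}
Second, if $\gamma_1,\gamma_2$ are loxodromic and $\rho(\delta),\rho(\delta')$ lie in a suitable nonempty Zariski open set, then
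\begin{equation}\label{equation:two}
\lambda(\rho(\gamma_1^n\delta\gamma_2^n\delta'))=n\lambda(\rho(\gamma_1))+n\lambda(\rho(\gamma_2))+\mc O(1).
\end{equation}

The next lemma allows us to impose conditions on $\partial\Gamma$ and on $G$ at the same time.

\begin{lemma}\label{lemma:generic}
Let $\xi\in\partial\Gamma$ and let $U\subset\partial\Gamma$ be a nonempty open set. Then $\{\rho(\delta)~:~\delta\xi\in U\}$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
By minimality, finitely many translates of $U$ cover $\partial\Gamma$. Hence finitely many left translates of the set in question cover $\rho(\Gamma)$. We conclude since $G$ is irreducible.
\end{proof}

\subsection{The algebraic cross ratio}

For $\varphi\in\fa^*$, $x\in\fn^-$ and $y\in\fn^+$ with $e^{-y}e^x\in\mc B$, we set
\[
\beta(x,y):=\varphi\big(\nu(e^{-y}e^x)\big).
\]

\begin{lemma}\label{lemma:beta}
The following statements hold:
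\begin{enumerate}[label=\emph{(\roman*)}]
\item $\rank\partial_x\partial_y\beta(0,0)=r(\varphi)$.
\item Let $\varphi$ be dominant. If $\partial_y\beta(x_1,0)=\partial_y\beta(x_2,0)$, then $e^{x_1}Q_\varphi=e^{x_2}Q_\varphi$.
\item Let $\varphi$ be dominant. If $e^{x_1}Q_\varphi=e^{x_2}Q_\varphi$, then $\beta(x_1,y)=\beta(x_2,y)$ whenever both sides are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{equation:nu}, $\beta(x,y)=\varphi(\nu(\exp(-\Ad(e^{-x})y)))$. The differential of $\varphi\circ\nu$ at the identity is $\langle h_\varphi,\cdot\rangle$. Hence
\begin{equation}\label{equation:moment}
\partial_y\beta(x,0)(\dot y)=-\langle\Ad(e^x)h_\varphi,\dot y\rangle .
\end{equation}

(i) Differentiating \eqref{equation:moment} at $x=0$ gives the bilinear form $\langle[h_\varphi,\dot x],\dot y\rangle$. The pairing between $\fn^-$ and $\fn^+$ is nondegenerate, so this form has rank $r(\varphi)$.

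(ii) Since $\Ad(e^x)h_\varphi\in h_\varphi+\fn^-$, formula \eqref{equation:moment} gives $\Ad(e^{x_1})h_\varphi=\Ad(e^{x_2})h_\varphi$. The centralizer of $h_\varphi$ is contained in $Q_\varphi$.

(iii) The form $\varphi$ is a linear combination of characters and of the $\chi_\alpha$ with $\alpha(h_\varphi)>0$. For such $\alpha$, the group $Q_\varphi$ preserves the line $\R v_\alpha$. The unipotent element $e^{-x_1}e^{x_2}\in Q_\varphi$ thus fixes $v_\alpha$, and it lies in the kernel of every character. We conclude by \eqref{equation:tits}.
\end{proof}

\subsection{Recognizing lattices}

\begin{lemma}\label{lemma:lattice}
Assume that $\partial\Gamma$ is a closed topological manifold of dimension $m\geq r(\varphi)$, and that there is a continuous injective equivariant map $\partial\Gamma\to G/Q_\varphi$. Then the symmetric space of $G$ has a rank one factor $X_0$ on which $\Gamma$ acts freely, properly and cocompactly. Moreover $\varphi\circ\lambda=c\,\ell_{X_0}+\chi$, where $c\in\R$, $\ell_{X_0}$ is the translation length on $X_0$, and $\chi:G\to\R$ is a homomorphism.
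\end{lemma}

\begin{proof}
By invariance of domain, $r(\varphi)=m$ and the image of the map is open. The image is also compact and $G/Q_\varphi$ is connected, so the map is a homeomorphism.

Let $\gamma$ be loxodromic. It has exactly two fixed points on $\partial\Gamma$. On the other hand $\rho(\gamma)$ is conjugate into $L$, so it has at least $|W\cdot h_\varphi|$ fixed points on $G/Q_\varphi$. Since $G/Q_\varphi$ is not a point, $|W\cdot h_\varphi|=2$. The orbit $W\cdot h_\varphi$ affinely spans a space whose dimension is the sum of the ranks of the simple factors on which $\varphi$ is nonzero. There is therefore exactly one such factor, and it has rank one. Let $X_0$ be its symmetric space. Then $G/Q_\varphi=\partial X_0$, and $\varphi\circ\lambda$ has the stated form.

Finally, $\Gamma$ acts properly and cocompactly on the distinct triples of $\partial\Gamma\simeq\partial X_0$, hence on $X_0$. The action is free because $\Gamma$ is torsion-free.
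\end{proof}

\begin{lemma}\label{lemma:thickening}
Assume that $\partial\Gamma$ is a closed topological manifold of dimension $m\geq r(\varphi)>0$. Assume that $\rho$ is $P_\theta$-Anosov, where $\theta$ contains every simple root $\alpha$ with $\alpha(h_\varphi)\neq0$. Then there is a continuous injective equivariant map $\partial\Gamma\to G/Q_\varphi$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is invariant under the opposition involution. There is then a continuous equivariant map $\iota:\partial\Gamma\to G/P_\theta$ which sends distinct points to transverse flags \cite{GGKW17}. Write $Q:=Q_\varphi$, and consider the closed orbit $\Theta:=P_\theta Q/Q\subset G/Q$.

We claim that $\Theta\cap w_0\Theta=\emptyset$, where $w_0$ is the longest element of $W$. Embed $G/Q$ in $\mathbb P(V)$ as the orbit of the highest weight line, where $V$ is a tensor product of representations $\tau_\alpha$. Choose $u\in\fa_+$ with $w_0u=-u$, such that the simple roots which do not vanish on $u$ are exactly those of $\theta$. The top eigenspace $V^+$ of $u$ in $V$ is $P_\theta$-invariant and contains the highest weight line. Hence $\Theta\subset\mathbb P(V^+)$ and $w_0\Theta\subset\mathbb P(V^-)$, where $V^-$ is the bottom eigenspace. Any simple factor on which $\varphi$ is nonzero acts nontrivially on $V$ and carries a root of $\theta$. Thus $u$ is not scalar on $V$, and $V^+\cap V^-=0$. This proves the claim.

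Every transverse pair has the form $(hP_\theta,hw_0P_\theta)$. By the claim, if $\iota(\xi)=h_\xi P_\theta$, the sets $h_\xi\Theta$ are pairwise disjoint as $\xi$ varies. Choose $h_\xi$ continuously for $\xi$ in an open subset $U$ of $\partial\Gamma$. Then $(\xi,z)\mapsto h_\xi z$ is a continuous injection $U\times\Theta\to G/Q$, so
\[
m+\dim\Theta\leq r(\varphi)\leq m.
\]
Hence $\dim\Theta=0$, that is, $P_\theta\subset Q$. The projection of $\iota$ to $G/Q$ is the required map.
\end{proof}

\section{Negatively curved manifolds}\label{section:metrics}

From now on $\Gamma=\pi_1(M)$ and $m:=\dim M-1$, so that $\partial\Gamma=\partial\widetilde M$ is a sphere of dimension $m$. We write $\ell:=\ell_g$.

\subsection{Reduction to a linear form}

\begin{lemma}\label{lemma:reduction}
Under the assumptions of Theorem \ref{theorem:convex} or of Theorem \ref{theorem:anosov}, after passing to a finite cover of $M$ and changing $G$ and $\rho$, we may assume that $(G,\rho)$ is as in \S\ref{section:structure} and that
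\begin{equation}\label{equation:linear}
\ell=\varphi\circ\lambda\circ\rho
\end{equation}
for some $\varphi\in\fa^*$ with $r(\varphi)>0$. We may further assume that one of the following holds:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\varphi$ is dominant;
\item $\rho$ is $P_\theta$-Anosov, where $\theta$ is the set of simple roots with $\alpha(h_\varphi)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the original group by $G_0$, with Cartan subspace $\fa_0$ and Jordan projection $\lambda_0$. On a subgroup of finite index, the Zariski closure of the image of $\rho$ is connected. We compose $\rho$ with the projection onto a Levi factor $G$ of this closure, which does not change $\lambda_0\circ\rho$. After conjugation, $\fa\subset\fa_0$, and $\lambda_0(h)$ is Weyl conjugate to $\lambda(h)$ for all $h\in G$.

A homomorphism $\Gamma\to\R$ vanishes on commutators, whereas $\ell>0$ on $\Gamma\setminus\{e\}$. It follows that $G$ has a root, since otherwise $\lambda$ would be a homomorphism. For the same reason, \eqref{equation:linear} implies $r(\varphi)>0$.

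\medskip
\emph{The case of Theorem \ref{theorem:convex}.} The restriction of $\Phi$ to $\fa$ is convex, homogeneous and invariant under the Weyl group of $G$. Let $\gamma_1,\gamma_2$ be loxodromic. By Lemma \ref{lemma:generic}, we can choose $\delta,\delta'$ such that \eqref{equation:two} holds, $\delta\gamma_2^+\neq\gamma_1^-$ and $\delta'\gamma_1^+\neq\gamma_2^-$. In negative curvature the last two conditions give
\[
\ell(\gamma_1^n\delta\gamma_2^n\delta')=n\ell(\gamma_1)+n\ell(\gamma_2)+\mc O(1).
\]
Dividing by $n$, we get $\Phi(u_1+u_2)=\Phi(u_1)+\Phi(u_2)$ for $u_i=\lambda(\rho(\gamma_i))$. Replacing the $\gamma_i$ by their powers and passing to the limit shows that $\Phi$ is additive on $\scrL$.

Let $u$ be a point of the relative interior of $\scrL$. It lies in the interior of $\fa_+$. By the Hahn--Banach theorem there is a linear form $\varphi\leq\Phi$ with $\varphi(u)=\Phi(u)$. On $\scrL$, the function $\Phi-\varphi$ is nonnegative, additive and homogeneous, and it vanishes at $u$. It therefore vanishes on $\scrL$, which gives \eqref{equation:linear}. For the reflection $s_\alpha$ in a simple root,
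\[
\varphi(s_\alpha u)\leq\Phi(s_\alpha u)=\Phi(u)=\varphi(u).
\]
Since $\alpha(u)>0$, this means $\alpha(h_\varphi)\geq0$. Thus (a) holds.

\medskip
\emph{The case of Theorem \ref{theorem:anosov}.} Let $|\cdot|_\infty$ be the stable word length. We use the criterion of Kassel and Potrie \cite{KP22}: a representation of a hyperbolic group is Anosov for a simple root $\alpha$ if and only if $\alpha(\lambda(\rho(\gamma)))\geq c|\gamma|_\infty$ for some $c>0$ and all $\gamma$.

By assumption, $\ell$ is a linear combination of the logarithms of the spectral radii of some representations $\tau\circ\rho$, where $\tau$ is a representation of $G_0$ with the following property: the logarithmic gap between the two largest moduli of eigenvalues of $\tau(\rho(\gamma))$ is at least $c|\gamma|_\infty$. This gap is also at least $c'\|\lambda(\rho(\gamma))\|$ for some $c'>0$. At each point of $\scrL\setminus\{0\}$, the largest weight of $\tau|_G$ is thus unique. This set is connected, so that weight is a fixed linear form $\chi_\tau\in\fa^*$. Hence \eqref{equation:linear} holds with $\varphi$ a linear combination of the $\chi_\tau$.

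Let $\alpha$ be a simple root of $G$ with $\alpha(h_\varphi)\neq0$. Then $\langle\chi_\tau,\alpha\rangle\neq0$ for some $\tau$. The form $s_\alpha\chi_\tau=\chi_\tau-k\alpha$, with $k>0$, is another weight of $\tau|_G$. So $k\,\alpha(\lambda(\rho(\gamma)))$ is at least the gap, hence at least $c|\gamma|_\infty$. Thus (b) holds.
\end{proof}

\subsection{Comparison of cross ratios}

We assume \eqref{equation:linear}, and we fix a loxodromic element $\gamma$. After conjugating $\rho$, we have $\rho(\gamma)\in L$ with $\nu(\rho(\gamma))$ in the interior of $\fa_+$. Then
\begin{equation}\label{equation:AB}
A:=\Ad(\rho(\gamma))|_{\fn^-},\qquad B:=\Ad(\rho(\gamma))^{-1}|_{\fn^+}
\end{equation}
are linear contractions. Let $\Gamma^+:=\rho^{-1}(N^-P^+)$ and $\Gamma^-:=\rho^{-1}(N^+P^-)$. Define $x:\Gamma^+\to\fn^-$ and $y:\Gamma^-\to\fn^+$ by
\begin{equation}\label{equation:xy}
\rho(\delta)\in e^{x(\delta)}P^+,\qquad\rho(\delta)\in e^{y(\delta)}P^-.
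\end{equation}
These maps have Zariski dense images. They satisfy $x(\gamma\delta)=Ax(\delta)$ and $y(\gamma^{-1}\delta)=By(\delta)$.

Fix a point $o$ on the axis of $\gamma$. Let $b_\xi$ be the Busemann function of $\xi\in\partial\Gamma$ which vanishes at $o$, and write $b_\pm:=b_{\gamma^\pm}$. For Busemann functions $b,b'$ centered at distinct points, set $[b,b']:=\min(b+b')$. The minimum is attained along the geodesic joining the two centers. The function $[b_\eta,b_\xi]$ is $-2$ times the Gromov product, so it is continuous for $\eta\neq\xi$ and tends to $-\infty$ at the diagonal. Define
\[
\Delta(\eta,\xi):=[b_\eta,b_\xi]-[b_\eta,b_+]-[b_-,b_\xi].
\]
This expression does not change if constants are added to $b_\eta$ or $b_\xi$.

No $\delta\in\Gamma$ maps $\gamma^+$ to $\gamma^-$. Indeed, by discreteness $\delta$ would then reverse the axis of $\gamma$, and it would fix a point of $\widetilde M$. Hence $\Delta(\delta_1\gamma^-,\delta_2\gamma^+)$ is always defined.

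\begin{lemma}\label{lemma:cross-ratio}
Let $\delta_1\in\Gamma^-$ and $\delta_2\in\Gamma^+$. Then
\[
\Delta(\delta_1\gamma^-,\delta_2\gamma^+)=\beta(x(\delta_2),y(\delta_1))
\]
whenever the right-hand side is defined.
\end{lemma}

\begin{proof}
For $\delta\in\Gamma$, set $C(\delta):=[b_-,b_+\circ\delta^{-1}]$. Locally uniformly in $z\in\widetilde M$,
\[
d(z,\gamma^n\delta z)-n\ell(\gamma)=d(\gamma^{-n}z,\delta z)-n\ell(\gamma)\longrightarrow b_-(\delta z)+b_+(z).
\]
The endpoints of the axis of $\gamma^n\delta$ converge to the distinct points $\delta^{-1}\gamma^-$ and $\gamma^+$. These axes therefore meet a fixed compact set, and we can take the minimum over $z$. We find $\ell(\gamma^n\delta)-n\ell(\gamma)\to C(\delta)$. Comparing with \eqref{equation:one} and \eqref{equation:linear} gives
\[
C(\delta)=\varphi(\nu(\rho(\delta)))\qquad\text{if }\rho(\delta)\in\mc B.
\]
Since the bracket is invariant under isometries,
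\[
\Delta(\delta_1\gamma^-,\delta_2\gamma^+)=C(\delta_1^{-1}\delta_2)-C(\delta_1^{-1})-C(\delta_2).
\]
Write $\rho(\delta_1)=e^yp_1$ and $\rho(\delta_2)=e^xp_2$, with $p_1\in P^-$ and $p_2\in P^+$. By \eqref{equation:nu}, the values of $\nu\circ\rho$ at $\delta_1^{-1}\delta_2$, $\delta_1^{-1}$ and $\delta_2$ are
\[
\nu(p_1^{-1})+\nu(e^{-y}e^x)+\nu(p_2),\qquad\nu(p_1^{-1}),\qquad\nu(p_2).
\]
The claim follows.
\end{proof}

\subsection{The dimension bound}

\begin{proposition}\label{proposition:rank-metric}
If $\rho$ is Zariski dense and \eqref{equation:linear} holds, then $r(\varphi)\leq m$.
\end{proposition}

\begin{proof}
The space $\mc G$ of oriented geodesics of $\widetilde M$ is a smooth symplectic manifold of dimension $2m$. We identify it topologically with the set of pairs $(\eta,\xi)$ of distinct backward and forward endpoints. The sets $\{\eta=\mathrm{const}\}$ and $\{\xi=\mathrm{const}\}$ are the images of the weak unstable and weak stable leaves of the geodesic flow. They are smooth Lagrangian submanifolds, and they depend continuously on $\eta$ and $\xi$ in the $C^\infty$ topology \cite{HPS77}.

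Let $T$ be the action of $\gamma$ on $\mc G$. The point $(\gamma^-,\gamma^+)$ is a hyperbolic fixed point of $T$, with stable manifold $\{\eta=\gamma^-\}$ and unstable manifold $\{\xi=\gamma^+\}$. We use the coordinates of \S\ref{section:rank}. For $\xi$ close to $\gamma^+$, the leaf of $\xi$ is locally a graph $\Lambda_{S_\xi}$. For $\eta$ close to $\gamma^-$, the leaf of $\eta$ is locally a graph $\Lambda'_{R_\eta}$. For every $\xi\neq\gamma^-$ the sequence $(S_{\gamma^n\xi})$ is unstable, and for every $\eta\neq\gamma^+$ the sequence $(R_{\gamma^{-n}\eta})$ is stable.

Consider the quadrilateral with vertices $(\gamma^-,\gamma^+)$, $(\gamma^-,\xi)$, $(\eta,\xi)$, $(\eta,\gamma^+)$ and sides in the leaves. Starting above $o$, lift it to the unit tangent bundle along strong unstable and strong stable leaves. The functions $b_-$, $b_\xi$, $b_\eta$, $b_+$ are constant on the four successive sides. Their values there are
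\[
0,\qquad[b_-,b_\xi],\qquad[b_\eta,b_\xi]-[b_-,b_\xi],\qquad-\Delta(\eta,\xi).
\]
The lift is thus closed up by a flow segment of signed length $\Delta(\eta,\xi)$. The Liouville form vanishes on the strong leaves, so Stokes' formula gives
\begin{equation}\label{equation:otal}
\Delta(\eta,\xi)=\pm\mc A(S_\xi,R_\eta),
\end{equation}
with a sign that depends only on conventions.

Let $E:=x(\Gamma^+)$ and $E':=y(\Gamma^-)$. For $x\in E$, choose $\delta_2$ with $x(\delta_2)=x$ and set $S_n^x:=S_{\gamma^n\delta_2\gamma^+}$. For $y\in E'$, choose $\delta_1$ with $y(\delta_1)=y$ and set $R_n^y:=R_{\gamma^{-n}\delta_1\gamma^-}$. For large $n$, Lemma \ref{lemma:cross-ratio} applies to $\gamma^{-n}\delta_1$ and $\gamma^n\delta_2$. With \eqref{equation:otal} it gives
\[
\mc A(S_n^x,R_n^y)=\pm\beta(A^nx,B^ny).
\]
We conclude by Theorem \ref{theorem:rank} and Lemma \ref{lemma:beta}\,(i).
\end{proof}

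\subsection{The boundary map}

In case (a) of Lemma \ref{lemma:reduction}, no boundary map is given in advance. We construct one from the cross ratio.

\begin{proposition}\label{proposition:boundary}
If $\rho$ is Zariski dense and \eqref{equation:linear} holds with $\varphi$ dominant, then there is a continuous injective equivariant map $\partial\Gamma\to G/Q_\varphi$.
\end{proposition}

\begin{proof}
Let $\mc Z\subset\partial\Gamma\times G/P$ be the closure of $\{(\delta\gamma^+,\rho(\delta)P)~:~\delta\in\Gamma\}$. It is compact and invariant, and it projects onto $\partial\Gamma$. Let $(\xi_1,F_1)$ and $(\xi_2,F_2)$ be points of $\mc Z$. It suffices to show that $\xi_1=\xi_2$ if and only if $F_1$ and $F_2$ have the same image in $G/Q_\varphi$. Indeed, the image of $\mc Z$ in $\partial\Gamma\times G/Q_\varphi$ is then the closed graph of an injective equivariant map.

By Lemma \ref{lemma:generic}, after translating both points by an element of $\Gamma$, we may assume that $\xi_i\neq\gamma^-$ and $F_i=e^{x_i}P$ with $x_i\in\fn^-$. Passing to the limit in Lemma \ref{lemma:cross-ratio}, we get
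\begin{equation}\label{equation:limit}
\Delta(\delta\gamma^-,\xi_i)=\beta(x_i,y(\delta)),\qquad i=1,2,
\end{equation}
for all $\delta\in\Gamma^-$ such that both sides are defined.

Assume that $\xi_1=\xi_2$. The function $F(y):=\beta(x_1,y)-\beta(x_2,y)$ is smooth near $0$. Apply \eqref{equation:limit} to $\gamma^{-n}\delta$. For each $y$ in the Zariski dense set $y(\Gamma^-)$, we find $F(B^ny)=0$ for large $n$. Lemma \ref{lemma:zariski}, with $\sigma$ the identity, gives $dF_0\circ B^n=\mc O(\eps^n)$ for every $\eps>0$. Since $B$ is invertible, $dF_0=0$. By Lemma \ref{lemma:beta}\,(ii), $e^{x_1}Q_\varphi=e^{x_2}Q_\varphi$.

Conversely, assume that $e^{x_1}Q_\varphi=e^{x_2}Q_\varphi$. By Lemma \ref{lemma:beta}\,(iii) and \eqref{equation:limit}, we have $\Delta(\eta,\xi_1)=\Delta(\eta,\xi_2)$ for all $\eta=\delta\gamma^-\notin\{\xi_1,\xi_2\}$ with $\rho(\delta)$ in a nonempty Zariski open set. These points $\eta$ are dense in $\partial\Gamma$ by Lemma \ref{lemma:generic}. So $[b_\eta,b_{\xi_1}]-[b_\eta,b_{\xi_2}]$ is constant on a dense set. If $\xi_1\neq\xi_2$, this difference would tend to $-\infty$ as $\eta\to\xi_1$. Hence $\xi_1=\xi_2$.
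\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorems \ref{theorem:convex} and \ref{theorem:anosov}]
We make the reduction of Lemma \ref{lemma:reduction}. By Proposition \ref{proposition:rank-metric}, $r(\varphi)\leq m$. There is a continuous injective equivariant map $\partial\Gamma\to G/Q_\varphi$, by Proposition \ref{proposition:boundary} in case (a) and by Lemma \ref{lemma:thickening} in case (b).

Lemma \ref{lemma:lattice} now provides a closed locally symmetric manifold $M_0:=\Gamma\backslash X_0$ of negative curvature, with
\[
\ell=(c\,\ell_{X_0}+\chi)\circ\rho .
\]
Translation lengths are invariant under inversion, while $\chi$ changes sign. Hence $\chi\circ\rho=0$ and $c>0$. After rescaling $M_0$, the manifolds $M$ and $M_0$ have the same marked length spectrum.

A closed negatively curved manifold with the marked length spectrum of a negatively curved locally symmetric one is isometric to it. This is \cite{Ham99} in dimension at least three, and \cite{Ota90,Cro90} in dimension two. So a finite cover of the original manifold is locally symmetric, and so is the manifold itself.

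If $G$ is simple and $\rho$ is Zariski dense, the reduction changes neither $G$ nor $\rho$. Then $X_0$ is the symmetric space of $G$, and $\rho(\Gamma)$ is a cocompact lattice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:equivalence}]
Item (i) implies (ii) through the action on $\widetilde M$. It implies (iii) through the adjoint representation of the isometry group of $\widetilde M$. For the converses we apply Theorem \ref{theorem:convex}. In case (ii), a subgroup of finite index acts through the identity component of the isometry group, and translation lengths are a $W$-invariant Euclidean norm of $\lambda$. In case (iii), we take $G=\mathrm{GL}_N(\R)$ and $\Phi(u)=c^{-1}\max_iu_i$.
\end{proof}

\section{Contact models}\label{section:models}

\subsection{The refraction flow}

Let $\Gamma<G$ and $\varphi$ be as in Theorem \ref{theorem:models}, and let $\rho$ be the inclusion. Write the Langlands decompositions of the two opposite parabolic subgroups as $P_\theta^\pm=M_\theta A_\theta N_\theta^\pm$. Set $H_\varphi:=\exp(\fa_\theta\cap\ker\varphi)$.

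We use the following result \cite{DMS25b}, \cite[\S7]{GLW26}. The group $\Gamma$ acts freely and properly on an $A_\theta$-invariant open subset of $G/M_\theta H_\varphi$. On the quotient, right translation by $e^{tu}$, with $u\in\fa_\theta$ and $\varphi(u)=1$, defines an analytic flow. The classes $[h]$ such that both flags $hP_\theta^\pm$ lie in the limit sets form a compact hyperbolic set $\scrK_\varphi$, and the restriction of the flow to this set is the refraction flow. Its strong stable and strong unstable leaves are the right orbits of $N_\theta^+$ and $N_\theta^-$ respectively.

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{theorem:models}]
(i) Write $\dim\mc N=2m+1$. Choose a loxodromic element $\gamma$ and conjugate $\Gamma$ as in \S\ref{section:metrics}. Define $A,B,x,y$ by \eqref{equation:AB} and \eqref{equation:xy}, and let $E,E'$ be the images of $x,y$. The point $[e]\in\scrK_\varphi$ is periodic, with period $\varphi(\lambda(\gamma))$.

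Let $x\in E$ and $y\in E'$ be small. The points $[e^x]$ and $[e^y]$ belong to $\scrK_\varphi$. They lie on the local strong unstable and the local strong stable leaf of $[e]$ respectively. Flowing $[e^x]$ backward for one period gives $[e^{Ax}]$, and flowing $[e^y]$ forward for one period gives $[e^{By}]$.

Write $e^{-y}e^x=n^-l\,n^+$ with $n^\pm\in N^\pm$ and $l\in L$, so that
\[
e^x(n^+)^{-1}=e^yn^-l .
\]
We have $N^\pm\subset N_\theta^\pm M_\theta$, and $\varphi$ vanishes on the intersection of $\fa$ with the Lie algebra of $M_\theta$. The identity therefore says that the local strong stable leaf of $[e^x]$ and the local strong unstable leaf of $[e^y]$ meet the same flow line, at times which differ by $\beta(x,y)$. This flow line lies in $\scrK_\varphi$, since its two flags are $e^xP_\theta^+$ and $e^yP_\theta^-$.

A time-preserving conjugacy preserves local strong stable and unstable sets, so the same configuration occurs in $\mc N$. Take a small smooth section transverse to the Reeb flow at the image of $[e]$. It is a symplectic manifold of dimension $2m$. Let $T$ be the inverse of the return map after time close to $\varphi(\lambda(\gamma))$. The local weak stable and weak unstable manifolds of the points of the hyperbolic set cut the section in smooth Lagrangian discs, which vary continuously in the $C^\infty$ topology.

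For $x\in E$, the weak stable manifolds of the images of $[e^{A^nx}]$ define an unstable sequence $(S_n^x)$ for $T$. For $y\in E'$, the weak unstable manifolds of the images of $[e^{B^ny}]$ define a stable sequence $(R_n^y)$. The contact form vanishes on the strong leaves, so Stokes' formula identifies the time difference above with a symplectic area:
\[
\mc A(S_n^x,R_n^y)=\pm\beta(A^nx,B^ny)\qquad\text{for large }n.
\]
Theorem \ref{theorem:rank} and Lemma \ref{lemma:beta}\,(i) give $r(\varphi)\leq m$.

\medskip
(ii) The local strong unstable sets of the refraction flow are homeomorphic to open subsets of $\partial\Gamma$. For a contact Anosov flow in dimension $2m+1$ they are discs of dimension $m$. Hence $\partial\Gamma$ is a closed topological manifold of dimension $m$, and $0<r(\varphi)\leq m$ by item (i). Since $\varphi\in\fa_\theta^*$, every simple root with $\alpha(h_\varphi)\neq0$ belongs to $\theta$. Lemmas \ref{lemma:thickening} and \ref{lemma:lattice} then apply. As $G$ is simple, $X_0$ is its whole symmetric space, which proves the claim.
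\end{proof}

\end{document}
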